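# Joint asymptotics for semi-nonparametric models under minimal smoothness

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how much smoothness is needed for joint inference on a Euclidean parameter $\theta$ and a function $g$ of a $d$-dimensional covariate. The models are defined by smooth estimating equations and include generalized partially linear models. Standard theory requires Hölder smoothness above $d/2$. We show that smoothness $s>d/4$ is enough, with no double robustness and no smoothness of the design density. A split-sample extrapolation of piecewise polynomial fits is then efficient for $\theta$ and asymptotically independent of the pointwise estimator of $g$. Likelihood ratio statistics for joint hypotheses have standard Chi-square limits. The threshold is exact for every nonlinear problem in the class. Below it the minimax rate is $n^{-2s/d+o(1)}$, which the same method attains. For binary regression we find the exact threshold for every analytic link. Randomizing the treatment removes the need for smoothness of $g$ only when the link is linear or exponential.

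## 1. Introduction

A semi-nonparametric model contains a Euclidean parameter $\theta$ and a functional parameter $g$, and inference is wanted on both. The leading example is the generalized partially linear model

$$E(Y\mid X,Z)=F\bigl(X^T\theta_0+g_0(Z)\bigr) \tag{1.1}$$

with a known link $F$. For scalar $Z$, Cheng and Shang [7] proved that the penalized estimators of $\theta_0$ and $g_0(z_0)$ are jointly normal and asymptotically independent. They obtained a Wilks theorem for joint hypotheses, and they reduced the smoothness that [17] had required of the least favorable direction. This raises a basic question: how much smoothness does inference of this kind really need?

Let $Z$ have dimension $d$. Let $\beta$ and $\alpha$ be the Hölder smoothness of $g_0$ and of the least favorable direction. General semiparametric theory [8, 18, 19] typically controls a quadratic remainder by estimating $g_0$ faster than $n^{-1/4}$, which requires $\beta>d/2$. Less suffices in special problems. For integral functionals of a univariate density the threshold is $1/4$ [1, 2, 13]. For the identity link in (1.1), $\alpha+\beta>d/2$ is enough [10]. The same condition marks the threshold for the standard doubly robust functionals [20, 21, 22]. The result closest to ours is that of Liu, Mukherjee, Newey and Robins [16], who estimate those functionals efficiently with no smoothness of the design density.

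These regression results use the fact that the remainder is a product of two different errors. Most nonlinear problems, including probit regression, lack this structure. Higher-order bias corrections are available for them [3, 5, 6], but we know of no result that identifies their threshold.

We answer the question for models defined by smooth estimating equations in which $g$ enters through $g(Z)$. The design density is only assumed to be bounded above and below. Put $s=\min\{(\alpha+\beta)/2,\beta\}$.

1. If $s>d/4$, then $\theta_0$ can be estimated efficiently, uniformly over the model. Asymptotic independence and a joint Wilks theorem hold under the same condition (Theorems 3.1 and 4.1).
2. If $\alpha\le\beta$, $s\le d/4$ and the problem is nonlinear, then no estimator has the efficient expansion uniformly. The minimax rate is $n^{-2s/d+o(1)}$ (Theorem 5.1 and Corollary 5.2).
3. In binary regression the threshold is exact for all $\alpha$ and $\beta$, even under correct specification. The requirement $\beta>d/4$ disappears precisely for linear and exponential links (Theorem 5.3).

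The estimator is simple. We fit local polynomials on cells that hold only a small power of $n$ observations. The approximation error is then negligible, but the many fitted coefficients create a large bias. We remove this bias by refitting on subsamples and extrapolating. The extrapolation is the generalized jackknife [24], in the split-sample form used for panel data in [9] and for smooth functionals in [14]. Our point is that, on cells, it works to any order and at no cost in variance, whatever the design.

The lower bounds use mixtures of local perturbations [2, 22], a cluster decomposition as in [25], and moment matching [15]. The last device was applied to treatment effects with discrete covariates in [27]. That a rough design should slow the rate for doubly robust functionals was anticipated in [21], and we claim no priority for such special cases of our bound.

Section 2 defines the estimator and gives its Bahadur representation. Sections 3 and 4 treat the joint limit distribution and joint tests. Section 5 contains the lower bounds, Section 6 gives examples, and Section 7 lists open questions. All proofs are in the Appendix.

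## 2. Preliminaries

### 2.1. Notation and model assumptions

We observe i.i.d. copies $T_1,\dots,T_n$ of $T=(W,Z)$, where $Z\in\mathbb I^d$ and $\mathbb I=[0,1]$. Known functions $\rho(T;\theta,a)\in\mathbb R^q$ and $\psi(T;\theta,a)\in\mathbb R^p$ are given for $\theta\in\mathbb R^p$ and $a\in\mathbb R^q$. The parameters satisfy

$$E\{\rho(T;\theta_0,g_0(Z))\mid Z\}=0,\qquad E\{\psi(T;\theta_0,g_0(Z))\}=0. \tag{2.1}$$

For a likelihood or quasi-likelihood $\ell(T;\theta,a)$, take $\rho=\partial_a\ell$ and $\psi=\partial_\theta\ell$. A subscript $0$ on these functions or their derivatives means evaluation at $(\theta_0,g_0(Z))$. Define

$$B(Z)=-E(\partial_a\rho_0\mid Z),\qquad G(Z)=-E(\partial_a\psi_0\mid Z)B(Z)^{-1},$$

$$\varphi=\psi_0-G(Z)\rho_0,\qquad \Omega=-E\{\partial_\theta\psi_0-G(Z)\partial_\theta\rho_0\},\qquad \Sigma=E\varphi\varphi^T.$$

We call $G$ the least favorable direction.

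The ball $C^\beta(L)$ consists of functions on $\mathbb I^d$ whose derivatives of order at most $r=\lceil\beta\rceil-1$ are bounded by $L$, those of order $r$ being $(\beta-r)$-Hölder with constant $L$. It is applied entrywise.

**Assumption A1.**

(a) $Z$ has a density $\pi$ with $C_0^{-1}\le\pi\le C_0$.

(b) $\rho$ and $\psi$ are infinitely differentiable in $(\theta,a)$. Let $\bar\rho_j(T)$ be the supremum of the absolute values of their partial derivatives of orders $0,\dots,j$ over $|\theta-\theta_0|\le C_0^{-1}$ and $|a-g_0(Z)|\le C_0^{-1}$. Then $E(\bar\rho_j^{\,r}\mid Z)\le C_{j,r}$ for all $j$ and $r$.

(c) $(a-a')^T\{\rho(T;\theta,a)-\rho(T;\theta,a')\}\le0$ for all $\theta,a,a'$, and $v^TB(Z)v\ge C_0^{-1}|v|^2$ for all $v$.

(d) $\|\Omega^{-1}\|\le C_0$.

**Assumption A2.** $g_0\in C^\beta(C_0)$ and $G\in C^\alpha(C_0)$, where $\alpha,\beta>0$.

The monotonicity in (c) holds for concave criteria, and it serves only to make the local fits unique. The next condition is a form of double robustness; compare [23]. It is optional.

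**Assumption A3.** $E\{\psi(T;\theta_0,a)-G(Z)\rho(T;\theta_0,a)\mid Z\}$ does not depend on $a$.

The effective smoothness is

$$s=\frac{\alpha+\beta}2\quad\text{under A3},\qquad s=\min\Bigl\{\frac{\alpha+\beta}2,\ \beta\Bigr\}\quad\text{otherwise}. \tag{2.2}$$

Let $\mathcal P$ be the class of all $(P,\theta_0,g_0)$ that satisfy (2.1) and the assumptions in force, with fixed constants. Our upper bounds and limit theorems hold along every sequence in $\mathcal P$, that is, uniformly. We write $\mathbb P_S$ for the empirical measure of $\{T_i:i\in S\}$ and $\mathbb P_n$ for that of the full sample.

### 2.2. Split-sample extrapolation

Partition $\mathbb I^d$ into cubes of side $h$, and put $m=nh^d$. Fix an integer $\kappa\ge\max(\alpha,\beta)-1$. Let $\mathcal G_h$ be the space of $\mathbb R^q$-valued functions that are polynomials of degree at most $\kappa$ on each cube. For a subsample $S$, let $\hat g_{S,\theta}\in\mathcal G_h$ solve

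$$\mathbb P_S\{f(Z)^T\rho(T;\theta,\hat g_{S,\theta}(Z))\}=0\qquad\text{for all }f\in\mathcal G_h .$$

This is a separate problem of fixed dimension in each cube. Put

$$\Psi_S(\theta)=\mathbb P_S\,\psi(T;\theta,\hat g_{S,\theta}(Z)).$$

Fix $k\ge1$. After discarding fewer than $k!$ observations, we may assume that $k!$ divides $n$. For each $j\le k$, split $\{1,\dots,n\}$ into consecutive blocks $S_{j1},\dots,S_{jj}$ of size $n/j$. Define

$$\widehat\Psi(\theta)=\sum_{j=1}^k\frac{\omega_j}{j}\sum_{l=1}^j\Psi_{S_{jl}}(\theta),\qquad \omega_j=(-1)^{j-1}\binom kj . \tag{2.3}$$

The same cubes are used for all blocks. The weights satisfy

$$\sum_j\omega_j=1,\qquad \sum_j\omega_jj^l=0\quad(1\le l<k). \tag{2.4}$$

The estimator $\hat\theta$ is the zero of $\widehat\Psi$ nearest to a uniformly consistent estimator $\tilde\theta$. The only role of $\tilde\theta$ is to select a root, and no rate is required of it.

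### 2.3. Bahadur representation

**Theorem 2.1 (Bahadur representation).** *Suppose that A1 and A2 hold, $h\to0$, and $m\ge n^\eta$ for some $\eta>0$. There is $r>0$ such that, with probability tending to one, $\widehat\Psi$ is well defined on $\{|\theta-\theta_0|\le r\}$ and has exactly one zero $\hat\theta$ there. It satisfies*

$$\hat\theta-\theta_0=\Omega^{-1}\mathbb P_n\varphi+O_P(h^{2s}+m^{-k})+o_P(n^{-1/2}). \tag{2.5}$$

*Moreover, $\sup_{|\theta-\theta_0|\le t_n}\|\partial_\theta\widehat\Psi(\theta)+\Omega\|=o_P(1)$ whenever $t_n\to0$.*

The case $k=1$ is the ordinary sieve estimator. If $\rho$ and $\psi$ come from a criterion that is concave in $(\theta,a)$, the zero for $k=1$ gives a nondegenerate stationary point of a concave function. It is therefore the global sieve maximizer, and this maximizer can serve as $\tilde\theta$.

## 3. Joint limit distribution

Fix $z_0\in\mathbb I^d$ and a cube $D_0\subset\mathbb I^d$ of side $b$ that contains $z_0$. Let $\hat g_\theta$ be the polynomial fit of Section 2.2 on $D_0$, computed from the full sample. Put $\hat g(z_0)=\hat g_{\hat\theta}(z_0)$.

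Write the polynomials of degree at most $\kappa$ as $\Phi(z)\gamma$, and define

$$K_b(z)=\Phi(z_0)\bigl[E\{1_{D_0}\Phi^TB\Phi\}\bigr]^{-1}\Phi(z)^T1_{D_0}(z),\qquad V_n=n^{-1}\operatorname{Var}\{K_b(Z)\rho_0\}.$$

**Theorem 3.1 (Joint limit distribution).** *Suppose that A1 and A2 hold with $s>d/4$. Choose $k$ with $s>kd/(4k-2)$, and take $m\asymp n^{1/(2k)}\log n$. Then*

$$\sqrt n(\hat\theta-\theta_0)=\Omega^{-1}\sqrt n\,\mathbb P_n\varphi+o_P(1). \tag{3.1}$$

*Suppose also that the eigenvalues of $\Sigma$ and of $E(\rho_0\rho_0^T\mid Z)$ are at least $C_0^{-1}$, that $b\to0$, and that $nb^d\ge n^\eta$ for some $\eta>0$. Then the eigenvalues of $V_n$ are of exact order $(nb^d)^{-1}$, and there are deterministic vectors $\mu_n=O(b^\beta)$ such that*

$$\begin{pmatrix}\sqrt n\,\Sigma^{-1/2}\Omega(\hat\theta-\theta_0)\\[2pt] V_n^{-1/2}\{\hat g(z_0)-g_0(z_0)-\mu_n\}\end{pmatrix}\xrightarrow{\ d\ }N(0,I_{p+q}). \tag{3.2}$$

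Thus the two estimators are asymptotically independent. The choice $b\asymp n^{-1/(2\beta+d)}$ gives the usual rate $n^{-\beta/(2\beta+d)}$ for $\hat g(z_0)$. The bias $\mu_n$ may be dropped if $nb^{d+2\beta}\to0$.

**Remark 3.1.** The function $\Omega^{-1}\varphi$ is the efficient influence function when only (2.1) is imposed [19]. It is also efficient in (1.1) when the true likelihood is used; see [17].

**Remark 3.2.** The thresholds for $k=1,2,3$ are $d/2$, $d/3$ and $3d/10$, and they decrease to $d/4$. Once $k$ is chosen, the cell size does not depend on $\alpha$ or $\beta$. For given $k$ the proof uses only $2k$ derivatives of $\rho$ and $\psi$.

## 4. Joint hypothesis testing

Let $q=1$, $\rho=\partial_a\ell$ and $\psi=\partial_\theta\ell$. Assume the information identities

$$\Sigma=\Omega,\qquad E(\rho_0^2\mid Z)=B(Z). \tag{4.1}$$

They hold for a true likelihood, and for a quasi-likelihood with correct variance function. As in [7], we test

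$$H_0:\ M\theta+Ng(z_0)=c,$$

where the $\nu\times(p+1)$ matrix $(M,N)$ has rank $\nu$.

Let $pl_S(\theta)=\sup_{g\in\mathcal G_h}\mathbb P_S\ell(T;\theta,g(Z))$. Define $pl(\theta)$ from the functions $pl_{S_{jl}}$ by the linear combination (2.3). Let $\ell^*(\theta,w)$ be the supremum of $\sum_{Z_i\in D_0}\ell(T_i;\theta,g(Z_i))$ over polynomials $g$ of degree at most $\kappa$ with $g(z_0)=w$. Put

$$\mathcal L(\theta,w)=n\,pl(\theta)+\ell^*(\theta,w)-\sup_{w'}\ell^*(\theta,w'),$$

$$\mathrm{LRT}_n=2\mathcal L(\hat\theta,\hat g(z_0))-2\sup\bigl\{\mathcal L(\theta,w):M\theta+Nw=c,\ |\theta-\hat\theta|\le1/\log n\bigr\}.$$

**Theorem 4.1 (Wilks phenomenon).** *Suppose that all conditions of Theorem 3.1 and (4.1) hold, and that $nb^{d+2\beta}\to0$. Under $H_0$, $\mathrm{LRT}_n\xrightarrow{d}\chi^2_\nu$.*

For example, the limit is $\chi^2_{p+1}$ for the hypothesis that $\theta=\theta_0$ and $g(z_0)=w_0$. It is $\chi^2_1$ for the hypothesis that $x_0^T\theta+g(z_0)=c$. No constant has to be estimated.

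## 5. Necessity of the smoothness conditions

### 5.1. General estimating equations

Some nonlinearity must be assumed, since $Eg_0(Z)$ with $g_0=E(W\mid Z)$ needs no smoothness at all.

Suppose that $\rho$ and $\psi$ depend on $T$ only through $W$. Let $Q$ be a law for $W$ such that $Q\times\mathrm{Unif}(\mathbb I^d)$ satisfies (2.1) and A1 with a constant $g_0\equiv a_0$. For bounded $u_1,u_2$ with $Q$-mean zero, put $Q_t=(1+t_1u_1+t_2u_2)Q$. Let $a(\theta,t)$ be the solution near $a_0$ of $Q_t\rho(W;\theta,a)=0$, and let

$$\Gamma(\theta,t)=Q_t\psi(W;\theta,a(\theta,t)).$$

**Assumption A4 (Nonlinearity).** For some $Q,u_1,u_2$, we have $\partial_{t_1}\partial_{t_2}\Gamma(\theta_0,0)\ne0$. If $\alpha<\beta$, we also require $Q(u_1\rho_0)=0$.

If $\alpha=\beta$, this only says that the equation for $\theta$, after elimination of $g$, is not linear to second order. When $Q(u_1\rho_0)=0$, differentiation gives

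$$\partial_{t_1}\partial_{t_2}\Gamma(\theta_0,0)=Q\{u_1(\partial_a\psi_0-G\partial_a\rho_0)\}\,B^{-1}Q(u_2\rho_0).$$

So A4 holds if $\rho_0$ has a nonsingular covariance and some entry of $\partial_a\psi_0-G\partial_a\rho_0$ lies outside the span of the entries of $\rho_0$.

**Theorem 5.1 (Lower bounds).** *Suppose that A4 holds and $\alpha\le\beta$, so that $s=(\alpha+\beta)/2$. Let $\mathcal P$ be defined by A1 and A2 with sufficiently large constants. The infima below are over all estimators.*

*(i) For every $\epsilon>0$,*

$$\liminf_n\ \inf_{\check\theta}\ \sup_{\mathcal P}P\bigl(|\check\theta-\theta_0|>n^{-2s/d-\epsilon}\bigr)\ge\tfrac12 .$$

*(ii) Let $s\le d/4$. Even if $Z$ is known to be uniform, no estimator satisfies (3.1) uniformly, and for some $c>0$,*

$$\liminf_n\ \inf_{\check\theta}\ \sup P\bigl(|\check\theta-\theta_0|>cn^{-4s/(4s+d)}\bigr)\ge\tfrac14 . \tag{5.1}$$

The parameters used in the proof converge to a single point, so these bounds do not come from a lack of global identification.

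Taking $m\asymp n^\eta$ in (2.5), with $\eta$ small and $k$ large, gives the rate $n^{-1/2}+n^{-2s/d+\epsilon}$. We therefore obtain the following characterization.

**Corollary 5.2 (Exact threshold and minimax exponent).** *In the setting of Theorem 5.1, suppose that a uniformly consistent $\tilde\theta$ exists. Then some estimator satisfies (3.1) uniformly if and only if $\alpha+\beta>d/2$. If $\alpha+\beta\le d/2$, the minimax rate is $n^{-(\alpha+\beta)/d+o(1)}$.*

### 5.2. Binary regression

Model (1.1) imposes more than (2.1), so it needs its own lower bound. Let $X,Y\in\{0,1\}$, and let $F$ be real analytic on $\mathbb R$ with $F'>0$. Fix a nondegenerate compact interval $\mathcal J$ on which $0<F<1$, and fix $L>\max\{1,\sup_{\mathcal J}|t|\}$.

Let $\mathcal B(\alpha,\beta)$ consist of the laws satisfying (1.1) such that:

- $L^{-1}\le\pi\le L$;
- $e(z)=P(X=1\mid Z=z)$ lies in $C^\alpha(L)$ and takes values in $[1/4,3/4]$;
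- $g_0\in C^\beta(L)$, and both $g_0$ and $\theta_0+g_0$ take values in $\mathcal J$.

Call $F$ *collapsible* if $F''/F'$ is constant, that is, if $F(t)=c_1+c_2t$ or $F(t)=c_1+c_2e^{c_3t}$. In this subsection, $s=(\alpha+\beta)/2$ for collapsible links and $s=\min\{(\alpha+\beta)/2,\beta\}$ for all others.

**Theorem 5.3 (Threshold for every link).**

*(i) If $s>d/4$, then Theorem 3.1 holds uniformly over $\mathcal B(\alpha,\beta)$ with $\rho=Y-F(\theta X+a)$ and $\psi=X\rho$. If $0<F<1$ on $\mathbb R$ and $F$ and $1-F$ are log-concave, then Theorems 3.1 and 4.1 also hold with the likelihood scores.*

*(ii) If $s\le d/4$, then (5.1) holds over $\mathcal B(\alpha,\beta)$, and no estimator satisfies (3.1) uniformly for either choice of scores. If $F$ is not collapsible and $\beta\le d/4$, these conclusions hold with $s=\beta$ even when $Z$ is uniform and $X$ is a fair coin independent of $Z$.*

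*(iii) For the logistic link with $\beta\le1$ and $s\le d/4$, the rate in (5.1) is attained. In particular, for $d\le2$ the logistic minimax rate is $n^{-\min\{1/2,\,4s/(4s+d)\}}$ for all $\alpha,\beta>0$.*

**Remark 5.1.** Linear and exponential links are known to be the ones for which omitting a covariate does not bias a randomized comparison [11]. Part (ii) shows that, for other links, no estimator can escape the resulting bias when $g_0$ is rough. A related distinction appears in the structure-agnostic bounds of [12]. There is no conflict with doubly robust logistic regression [26]. That method uses $E(X\mid Z,Y=0)$, which in $\mathcal B(\alpha,\beta)$ need not be smoother than $g_0$.

## 6. Examples

**Example 6.1 (Generalized partially linear models).** Let $X$ and $\theta_0$ be bounded, and let $\ell=\ell(Y;X^T\theta+a)$ be concave in its second argument. With $I=-E(\ddot\ell_0\mid X,Z)$,

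$$G(Z)=\frac{E(IX\mid Z)}{E(I\mid Z)},\qquad \Omega=E\{I(X-G)(X-G)^T\}.$$

Assumption A1(b) holds for Gaussian, Poisson, gamma, logistic and probit regression. For $d=1$, Theorems 3.1 and 4.1 need only $\beta>1/4$ and $\alpha+\beta>1/2$. By comparison, the explicit corollaries in [7] assume Sobolev order above $1+\sqrt3/2$ for $g_0$ and above $1/2$ for $G$. Their estimator is the smoothing spline, and their criterion needs only three derivatives.

For the Gaussian linear model and the log-linear Poisson and gamma models, A3 holds, and $\alpha+\beta>d/2$ is enough. Varying coefficient models are covered by taking $q>1$.

**Example 6.2 (Smooth functionals of a regression).** Let $W$ be bounded, $g_0=E(W\mid Z)$ and $\theta_0=Ef(g_0(Z))$ for a smooth $f$. Take $\rho=W-a$ and $\psi=f(a)-\theta$. Then $G=-\nabla f(g_0)^T$, so $\alpha=\beta$. The zero of $\widehat\Psi$ is explicit, and A4 holds whenever $f$ is not affine.

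Hence efficient estimation is possible exactly when $\beta>d/4$. Otherwise the minimax rate is $n^{-2\beta/d+o(1)}$. This covers average log odds ratios and the conditional mutual information of finite-valued variables, when the conditional probabilities are bounded away from zero.

**Example 6.3 (Missing responses).** Let $Y$ be observed when $R=1$. Take $\rho=R(Y-a)$ and $\psi=a-\theta$. Then $G=-1/P(R=1\mid Z)$ and A3 holds. Theorem 3.1 recovers the sufficiency of $\alpha+\beta>d/2$ proved in [16], without constructing higher-order influence functions.

## 7. Future work

Several questions remain open. Corollary 5.2 leaves a factor $n^{o(1)}$ undetermined, and our general lower bound assumes $\alpha\le\beta$. Under correct specification of (1.1), Theorem 5.3(iii) shows that the rate below the threshold can be faster than $n^{-2s/d}$. We have not determined that rate for general links. Our proof also needs smooth estimating functions and a nuisance parameter that can be fitted cell by cell. Quantile regression, additive nuisance functions and the Cox model would therefore need further arguments.

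## Appendix

Constants $C$ and $c$ depend only on the fixed constants of the problem and on $k$ and $\kappa$.

We repeatedly use the following form of the implicit function theorem, which follows from the contraction principle. Let $f(x,u)$ have derivatives up to order $j\ge2$ bounded by $C$ on a fixed ball around the origin, and let $\|\partial_uf(0,0)^{-1}\|\le C$. Then there are $r,\delta,C'$, depending only on these bounds, with the following property. If $|f(0,0)|\le\delta$ and $|x|\le\delta$, then $f(x,\cdot)$ has a unique zero $u(x)$ in $\{|u|\le r\}$, and

$$|u-u(x)|\le C'|f(x,u)|\qquad(|u|\le r). \tag{A.1}$$

The derivatives of $u(\cdot)$ up to order $j$ are bounded by $C'$.

### A.1. The population fit

For a cube $D$ of side $h$ with corner $z_D$, put $\pi_D=P(Z\in D)\asymp h^d$. Write the polynomials as $\Phi_D(z)\gamma$, using monomials in $(z-z_D)/h$. By A1(a),

$$E\{|\Phi_Dv|^2\mid Z\in D\}\asymp\sup_D|\Phi_Dv|^2\asymp|v|^2. \tag{A.2}$$

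Define

$$R_D(\theta,\gamma)=\pi_D^{-1}1_D\Phi_D^T\rho(T;\theta,\Phi_D\gamma),\qquad U_D(\theta,\gamma)=\pi_D^{-1}1_D\psi(T;\theta,\Phi_D\gamma).$$

**Lemma A.1.** *For small $h$ there is $\gamma_D$ with $PR_D(\theta_0,\gamma_D)=0$ and the following properties. The matrix $H_D=-P\partial_\gamma R_D(\theta_0,\gamma_D)$ equals $E(\Phi_D^TB\Phi_D\mid Z\in D)+O(h^\beta)$, and $v^TH_Dv\ge c|v|^2$. The functions defined on each $D$ by*

$$g_h=\Phi_D\gamma_D,\qquad G_h=-P\partial_\gamma U_D(\theta_0,\gamma_D)H_D^{-1}\Phi_D^T$$

*satisfy*

$$\|g_h-g_0\|_\infty\le Ch^\beta,\qquad \|G_h-G\|_\infty\le Ch^{\alpha\wedge\beta},\qquad |E\psi(T;\theta_0,g_h(Z))|\le Ch^{2s}.$$

*Proof.* Let $\Phi_D\gamma^\circ$ be a Taylor polynomial of $g_0$, with error $O(h^\beta)$ on $D$. By (2.1) and A1(b), $PR_D(\theta_0,\gamma^\circ)=O(h^\beta)$ and

$$-P\partial_\gamma R_D(\theta_0,\gamma^\circ)=E(\Phi_D^TB\Phi_D\mid Z\in D)+O(h^\beta).$$

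This matrix is uniformly positive definite by A1(c) and (A.2). The implicit function theorem gives $\gamma_D=\gamma^\circ+O(h^\beta)$, and with it the claims on $g_h$ and $H_D$.

Next let $G^\circ=\Lambda_D\Phi_D^T$ be a Taylor polynomial of $G$, with error $O(h^\alpha)$. Then

$$-P\partial_\gamma U_D(\theta_0,\gamma_D)=E(GB\Phi_D\mid Z\in D)+O(h^\beta)=\Lambda_DH_D+O(h^{\alpha\wedge\beta}).$$

This proves the claim on $G_h$.

Finally, the equations for $\gamma_D$ give $E\{G^\circ\rho(T;\theta_0,g_h)\}=0$. Hence

$$E\psi(T;\theta_0,g_h)=E\{(\psi-G\rho)(T;\theta_0,g_h)\}+E\{(G-G^\circ)\rho(T;\theta_0,g_h)\}.$$

Conditioning on $Z$ shows that the last term is $O(h^{\alpha+\beta})$. In the first term on the right, $E\varphi=0$ and $E(\partial_a\psi_0-G\partial_a\rho_0\mid Z)=0$. That term is therefore $O(h^{2\beta})$, and it is zero under A3. ∎

### A.2. Expansion in one block

Let $\xi_D(T)$ be the vector of all partial derivatives of $(R_D,U_D)$ of orders $0,\dots,2k-1$ at $(\theta_0,\gamma_D)$. For a block $S$, put $\Delta_{S,D}=(\mathbb P_S-P)\xi_D$.

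Since $|\xi_D|\le C\pi_D^{-1}1_D\bar\rho_{2k}$, we have $E|\xi_D|^r\le C_r\pi_D^{1-r}$. Rosenthal's inequality gives, for $r\ge2$,

$$E|\Delta_{S,D}|^r\le C_r(m^{-r/2}+m^{1-r})\le C_rm^{-r/2}. \tag{A.3}$$

The same bound holds for the centered mean of $\pi_D^{-1}1_D\bar\rho_{2k}$. There are at most $n$ cubes, and $m\ge n^\eta$. Markov's inequality with large $r$ therefore shows that the event

$$\mathcal E=\Bigl\{\max_{S,D}|\Delta_{S,D}|\le m^{-1/4},\ \ \max_{S,D}\mathbb P_S(\pi_D^{-1}1_D\bar\rho_{2k})\le C\Bigr\}$$

has probability tending to one.

**Lemma A.2.** *For some $\delta>0$ and all large $n$, the following holds on $\mathcal E$. For $|\theta-\theta_0|\le\delta$, the map $\mathbb P_SR_D(\theta,\cdot)$ has exactly one zero $\hat\gamma_{S,D}(\theta)$. It has bounded derivative in $\theta$, and*

$$|\hat\gamma_{S,D}(\theta)-\gamma_D|\le C(|\Delta_{S,D}|+|\theta-\theta_0|),$$

$$\|\partial_\theta\Psi_S(\theta)+\Omega\|\le C(h^{\alpha\wedge\beta}+m^{-1/4}+|\theta-\theta_0|). \tag{A.4}$$

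*Proof.* On $\mathcal E$, the maps $\mathbb P_SR_D$ and $\mathbb P_SU_D$ have bounded derivatives up to order $2k$ on a fixed ball around $(\theta_0,\gamma_D)$. At the center, $\mathbb P_SR_D=O(|\Delta_{S,D}|)$ and $\partial_\gamma\mathbb P_SR_D=-H_D+O(m^{-1/4})$. The implicit function theorem gives a local zero $\hat\gamma$ with the stated bounds. For small $\delta$, the Jacobian at $\hat\gamma$ is negative definite.

For $v\ne0$, the function $t\mapsto v^T\mathbb P_SR_D(\theta,\hat\gamma+tv)$ is nonincreasing by A1(c). It is negative for small $t>0$, so there is no other zero.

Implicit differentiation gives

$$\partial_\theta\Psi_S=\sum_D\pi_D\bigl\{\mathbb P_S\partial_\theta U_D-\mathbb P_S\partial_\gamma U_D(\mathbb P_S\partial_\gamma R_D)^{-1}\mathbb P_S\partial_\theta R_D\bigr\},$$

evaluated at $(\theta,\hat\gamma_{S,D}(\theta))$. Replacing this point by $(\theta_0,\gamma_D)$, and $\mathbb P_S$ by $P$, costs $O(m^{-1/4}+|\theta-\theta_0|)$. The result is $E\{(\partial_\theta\psi-G_h\partial_\theta\rho)(T;\theta_0,g_h)\}$, which equals $-\Omega+O(h^{\alpha\wedge\beta})$ by Lemma A.1. ∎

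**Lemma A.3.** *Put $\varphi_h=(\psi-G_h\rho)(T;\theta_0,g_h(Z))$. There are homogeneous polynomials $\Pi_{D,r}$ of degree $r$, with bounded nonrandom coefficients that do not depend on $S$, such that on $\mathcal E$*

$$\Psi_S(\theta_0)=E\psi(T;\theta_0,g_h)+(\mathbb P_S-P)\varphi_h+\mathcal N_S+O\Bigl(\sum_D\pi_D|\Delta_{S,D}|^{2k}\Bigr),$$

*where*

$$\mathcal N_S=\sum_D\pi_D\sum_{r=2}^{2k-1}\Pi_{D,r}(\Delta_{S,D}).$$

*Proof.* Fix $D$. For a vector $x$ of the same length as $\xi_D$, let $R_x(u)$ and $U_x(u)$ be the polynomials of degree $2k-1$ whose derivatives at $u=0$ are the corresponding $\gamma$-derivative entries of $P\xi_D+x$. Then $R_0(0)=0$ and $\partial_uR_0(0)=-H_D$.

For small $x$, let $u(x)$ be the local zero of $R_x$, and put $\Theta(x)=U_x(u(x))$. The function $\Theta$ is nonrandom and has bounded derivatives up to order $2k$.

Write $\Delta=\Delta_{S,D}$ and $\hat u=\hat\gamma_{S,D}(\theta_0)-\gamma_D$. The polynomials $R_\Delta$ and $U_\Delta$ are the Taylor polynomials of the sample maps, and $|\hat u|\le C|\Delta|$. Hence $|R_\Delta(\hat u)|\le C|\Delta|^{2k}$. By (A.1), $|\hat u-u(\Delta)|\le C|\Delta|^{2k}$. It follows that

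$$\mathbb P_SU_D(\theta_0,\gamma_D+\hat u)=\Theta(\Delta)+O(|\Delta|^{2k}).$$

Now expand $\Theta$ at zero to order $2k-1$. The constant term is $PU_D$. The linear term is

$$(\mathbb P_S-P)U_D+(P\partial_\gamma U_D)H_D^{-1}(\mathbb P_S-P)R_D=\pi_D^{-1}(\mathbb P_S-P)(1_D\varphi_h).$$

Multiply by $\pi_D$ and sum over $D$. ∎

### A.3. Proof of Theorem 2.1

By (A.3), the remainder in Lemma A.3 is $O_P(m^{-k})$. We next find the mean and variance of $\mathcal N_S$, which is defined on the whole sample space.

*Mean.* By the moment–cumulant formula, the expectation of a product of $r$ coordinates of $\Delta_{S,D}$ is a sum over partitions of $\{1,\dots,r\}$ into sets of size at least two. A partition with $r-l$ sets contributes $|S|^{-l}$ times a product of joint cumulants of $\xi_D$, where $l\ge1$.

A cumulant of order $i$ is $O(\pi_D^{1-i})$, so this product is $O(\pi_D^{-l})$. For $|S|=n/j$ we obtain the exact identity

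$$E\mathcal N_S=\sum_{l=1}^{2k-2}c_l\,(j/m)^l,$$

with bounded coefficients $c_l$ that do not depend on $j$. By (2.4), the combination (2.3) cancels all terms with $l<k$. What remains is $O(m^{-k})$.

*Variance.* Let $\mathcal N_S^{(i)}$ be obtained from $\mathcal N_S$ by replacing every $\xi_D(T_i)$ by zero. It does not depend on $T_i$. The Efron–Stein inequality [4, Theorem 3.1] gives

$$E|\mathcal N_S-E\mathcal N_S|^2\le\sum_{i\in S}E|\mathcal N_S-\mathcal N_S^{(i)}|^2 .$$

Only the cube $D$ that contains $Z_i$ is affected. Write $\Delta_{S,D}=x+y$ with $y=\xi_D(T_i)/|S|$. For each fixed $D$, the vector $x$ is independent of $T_i$ and obeys the moment bounds (A.3). Also $|y|\le C\bar\rho_{2k}(T_i)/m$, and

$$|\Pi_{D,r}(x+y)-\Pi_{D,r}(x)|\le C|y|(|x|+|y|)^{r-1}.$$

Since $r\ge2$ and $\pi_D/m\asymp1/n$, conditioning on $Z_i$ gives $E|\mathcal N_S-\mathcal N_S^{(i)}|^2\le C/(n^2m)$. Thus $\mathcal N_S-E\mathcal N_S=O_P((nm)^{-1/2})$.

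*Conclusion.* For each $j$, the measures $\mathbb P_{S_{jl}}$ average to $\mathbb P_n$. Since $\sum_j\omega_j=1$, the linear term of $\widehat\Psi(\theta_0)$ is $(\mathbb P_n-P)\varphi_h$. By Lemma A.1, $\|\varphi_h-\varphi\|_{L_2(P)}\le Ch^{\alpha\wedge\beta}$, and the constant term is $O(h^{2s})$. Therefore

$$\widehat\Psi(\theta_0)=\mathbb P_n\varphi+O_P(h^{2s}+m^{-k})+o_P(n^{-1/2}). \tag{A.5}$$

The bound (A.4) also holds for $\widehat\Psi$, which proves the last claim of the theorem. It shows that $\theta\mapsto\theta+\Omega^{-1}\widehat\Psi(\theta)$ has Lipschitz constant at most $1/2$ on a ball of fixed radius $r$ around $\theta_0$. By (A.5), this map sends the ball into itself with probability tending to one. Its unique fixed point satisfies

$$\hat\theta-\theta_0=\{\Omega+o_P(1)\}^{-1}\widehat\Psi(\theta_0),$$

which gives (2.5). ∎

### A.4. Proofs of Theorems 3.1 and 4.1

*Proof of Theorem 3.1.* For the stated $m$, we have $m^{-k}=o(n^{-1/2})$. Also $h^{2s}=(m/n)^{2s/d}=o(n^{-1/2})$, because $(2k-1)s/(kd)>1/2$. This proves (3.1).

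Apply the cellwise statements of Lemmas A.1 and A.2 to $D=D_0$, with $b$ in place of $h$ and the full sample as $S$. Put $\mu_n=\Phi_D(z_0)\gamma_D-g_0(z_0)=O(b^\beta)$. Expanding the local equation gives

$$\hat\gamma_{S,D}(\hat\theta)-\gamma_D=H_D^{-1}\mathbb P_nR_D(\theta_0,\gamma_D)+O_P\bigl((nb^d)^{-1}+n^{-1/2}\bigr).$$

Both $R_D(\theta_0,\gamma_D)$ and $\pi_D^{-1}1_D\Phi_D^T\rho_0$ have mean zero, and their $L_2$ distance is $O(b^{\beta-d/2})$. With the expression for $H_D$ in Lemma A.1, this yields

$$\hat g(z_0)-g_0(z_0)-\mu_n=\mathbb P_n(K_b\rho_0)+o_P((nb^d)^{-1/2}).$$

The basis contains the constants, so $|\Phi_D(z_0)^Tv|\asymp|v|$. By (A.2), the eigenvalues of $V_n$ are of exact order $(nb^d)^{-1}$.

The i.i.d. vectors $(\Sigma^{-1/2}\varphi,\ (nV_n)^{-1/2}K_b\rho_0)$ have mean zero and fourth moments $O(b^{-d})$. Each of the two components has identity covariance. Their cross-covariance is $O(b^{d/2})$, because $|K_b|\le Cb^{-d}1_{D_0}$. Lyapunov's theorem gives (3.2). ∎

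*Proof of Theorem 4.1.* Put $t_n=1/\log n$. All statements below are uniform in $|\theta-\hat\theta|\le t_n$. The gradient of $pl$ is $\widehat\Psi$, so Theorem 2.1 gives

$$2n\{pl(\hat\theta)-pl(\theta)\}=\{1+o_P(1)\}\,n(\theta-\hat\theta)^T\Omega(\theta-\hat\theta).$$

The criterion on $D=D_0$ is concave in $\gamma$. On every shrinking neighborhood of $(\theta_0,\gamma_D)$, its Hessian is $-n\pi_D\{H_D+o_P(1)\}$. By (4.1),

$$V_n=\{1+o(1)\}\,\Phi_D(z_0)(n\pi_DH_D)^{-1}\Phi_D(z_0)^T.$$

By concavity, the maximizer subject to $g(z_0)=w$ lies within $C|w-\hat g_\theta(z_0)|$ of the unconstrained one when this distance is small. Hence, for $|w-\hat g_\theta(z_0)|\le t_n$,

$$2\Bigl\{\sup_{w'}\ell^*(\theta,w')-\ell^*(\theta,w)\Bigr\}=\{1+o_P(1)\}\frac{\{w-\hat g_\theta(z_0)\}^2}{V_n}.$$

For the remaining $w$, concavity of $\ell^*(\theta,\cdot)$ bounds the left side below by $\{1+o_P(1)\}t_n^2/V_n$, which diverges.

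Use the coordinates $x=(\sqrt n\,\Omega^{1/2}(\theta-\theta_0),\ V_n^{-1/2}(w-g_0(z_0)))$, and let $\hat x$ correspond to $(\hat\theta,\hat g(z_0))$. Lemma A.2 gives

$$V_n^{-1/2}|\hat g_\theta(z_0)-\hat g(z_0)|\le Cb^{d/2}\sqrt n\,|\theta-\hat\theta|.$$

So on the region $|w-\hat g_\theta(z_0)|\le t_n$,

$$2\{\mathcal L(\hat\theta,\hat g(z_0))-\mathcal L(\theta,w)\}=\{1+o_P(1)\}|x-\hat x|^2.$$

In these coordinates, $H_0$ is a nonrandom linear subspace of codimension $\nu$. The projection of $\hat x$ onto it is $O_P(1)$, so it lies in the region just considered with probability tending to one. Thus $\mathrm{LRT}_n$ is $1+o_P(1)$ times the squared distance from $\hat x$ to this subspace. By Theorem 3.1, $\hat x\xrightarrow{d}N(0,I_{p+1})$. Rotation invariance of this law completes the proof. ∎

### A.5. A testing lemma

Let $Z$ be uniform. Under hypothesis $\iota\in\{0,1\}$, draw a random conditional density $p_\iota(w\mid z)$, and then draw an i.i.d. sample from the resulting law. The densities are taken with respect to a fixed probability measure and have values in $[1/C,C]$.

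We suppose that $p_\iota$ is built from independent random variables, and that points at sup-distance at least $2h$ involve disjoint sets of these variables. For points $(w_i,z_i)$, $i\le l$, put

$$f_\iota=E\prod_{i\le l}p_\iota(w_i\mid z_i).$$

**Lemma A.4.** *Suppose that $f_0=f_1$ for $l=1$, and that $|f_0-f_1|\le C^l\tau$ for all $l$. If $nh^d$ is below a small constant, the total variation distance between the two laws of the sample satisfies $\mathrm{TV}^2\le C'n^2h^d\tau^2$.*

*Proof.* Condition on the $Z_i$, and join two of them when their sup-distance is less than $2h$. Both conditional densities factor over the connected components. Singletons contribute identical factors. A component of size $l\ge2$ has squared Hellinger distance at most $C^{3l}\tau^2$.

By counting spanning trees, the expected number of components of size $l$ is at most

$$\binom nl l^{l-2}(4h)^{d(l-1)}\le ne^l(4^dnh^d)^{l-1}.$$

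The squared Hellinger distance is subadditive over products and dominates $\mathrm{TV}^2$. Summing over $l\ge2$ proves the claim. ∎

We use the lemma with $\tau=h^{2s}$, $s\le d/4$ and $h\asymp c_*n^{-2/(4s+d)}$. For small $c_*$, it gives $\mathrm{TV}\le1/2$.

In each application, the parameter under hypothesis $\iota$ is $\theta^\iota+o(\tau)$ uniformly, where $|\theta^1-\theta^0|\ge c\tau$. The usual reduction from estimation to testing then gives (5.1). For $s<d/4$, this also rules out (3.1).

For $s=d/4$ we argue as follows. Now $h^d\asymp1/n$ and $\tau\asymp n^{-1/2}$. In each application, $p_\iota(w\mid z)$ converges uniformly to a fixed density of $W$. The influence function $\Omega^{-1}\varphi$ converges uniformly in $L_2(P)$ to a fixed function $f^\circ(W)$. If $\check\theta$ satisfied (3.1) uniformly, then under hypothesis $\iota$,

$$\check\theta-\mathbb P_nf^\circ=\theta^\iota-Pf^\circ+o_P(n^{-1/2}).$$

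The random number $Pf^\circ=\int E(f^\circ\mid Z=z)\,dz$ has the same mean under both hypotheses, because $f_0=f_1$ for $l=1$. Its integrand is within $o(1)$ of a constant and has dependence range $2h$. Its variance is therefore $o(h^d)=o(1/n)$.

So the statistic $\check\theta-\mathbb P_nf^\circ$ would separate the hypotheses with error probabilities tending to zero. This contradicts $\mathrm{TV}\le1/2$.

### A.6. Proof of Theorem 5.1

*Perturbations.* Put $\tau=h^{2s}=h^{\alpha+\beta}$. If $\alpha=\beta$, polarization gives a bounded mean-zero $u$ along which $\Gamma(\theta_0,\cdot)$ has a nonzero second derivative, and we set $u_h=h^\beta u$. If $\alpha<\beta$, we set $u_h=h^\alpha u_1+h^\beta u_2$.

For $|t|\le2$, let $\tilde a(\theta,t)$, $\tilde\Gamma(\theta,t)$ and $\tilde G(\theta,t)$ be the local solution, the equation for $\theta$ and the least favorable direction under $(1+tu_h)Q$. We claim two facts.

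(a) $\tilde\Gamma(\theta_0,t)=c_ht+\tau t^2\{v+o(1)\}$ uniformly in $t$, with $v\ne0$.

(b) For $|\theta-\theta_0|\le C\tau$, the $t$-derivatives of every positive order are $O(h^\beta)$ for $\tilde a$ and $O(h^\alpha)$ for $\tilde G$.

For $\alpha=\beta$ these follow from Taylor's theorem and the chain rule. For $\alpha<\beta$, the condition $Q(u_1\rho_0)=0$ gives $a(\theta_0,(t_1,0))=a_0$. Hence $\Gamma(\theta_0,(t_1,0))$ is linear in $t_1$. Writing $\Gamma_i$ and $\Gamma_{12}$ for the derivatives at $(\theta_0,0)$, we get

$$\Gamma(\theta_0,(t_1,t_2))=\Gamma_1t_1+\Gamma_2t_2+\Gamma_{12}t_1t_2+O(t_1^2|t_2|+t_2^2).$$

This proves (a). Moreover, every pure $t_1$-derivative of $a$ is $O(|\theta-\theta_0|+|t_2|)$, and (b) follows by the chain rule.

Let $\pi$ be a density with values in $[1/2,3/2]$. Let $t(z)$ satisfy $|t|\le2$ and $\int\pi t=0$, and let its derivatives of order $j$ be $O(h^{-j})$. Take $Z\sim\pi$, and give $W$ the conditional law $(1+t(Z)u_h)Q$.

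Since $\partial_\theta\Gamma(\theta_0,0)=-\Omega$, fact (a) shows that the equation $\int\pi(z)\tilde\Gamma(\theta,t(z))\,dz=0$ has a solution

$$\theta=\theta_0+\tau\,\Omega^{-1}v\int\pi t^2+o(\tau). \tag{A.6}$$

The constructed law satisfies (2.1) with this $\theta$ and $g=\tilde a(\theta,t(\cdot))$. It satisfies A2 by (b), and A1 by continuity, after enlarging the constants. It therefore belongs to $\mathcal P$.

Fix a nonzero smooth $\chi$ with $|\chi|\le1$ and $\int\chi=0$, supported in the interior of the half $\{z_1<1/2\}$ of the unit cube. For each cube $D$ of the partition, put $\chi_D(z)=\chi((z-z_D)/h)$.

*Part (i).* Take $m=nh^d\asymp n^{-\eta}$, and fix an integer $K>1/\eta$. Place mass $2^{-K}\binom{K+1}j$ at the point $1/2+j/(K+1)$. Let $\nu_0$ consist of the masses with even $j$, and $\nu_1$ of those with odd $j$.

These are probability laws on $[1/2,3/2]$, and their difference is a finite difference operator of order $K+1$. So their first $K$ moments agree. The derivative of order $K+1$ of $1/x$ has constant sign, and hence $\int x^{-1}d\nu_0\ne\int x^{-1}d\nu_1$.

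Under hypothesis $\iota$, draw $x_D$ independently from $\nu_\iota$. Let $\pi=x_D$ on the half of $D$ that supports $\chi_D$, and $\pi=2-x_D$ on the other half. Put $t=\chi_D/x_D$ on $D$.

Each cube has probability $h^d$. The density of $(W,Z)$ on $D$, relative to $Q$ times Lebesgue measure, is

$$\pi(z)+\chi_D(z)u_h(w),$$

which is affine in $x_D$. Given the cube memberships, the joint density of $l$ observations in $D$ is thus a polynomial of degree $l$ in $x_D$. Its average is the same under both hypotheses if $l\le K$. Consequently,

$$\mathrm{TV}\le P(\text{some cube holds more than }K\text{ points})\le h^{-d}m^{K+1}=nm^K\to0 .$$

On the other hand, $\int\pi t=0$, and in probability

$$\int\pi t^2=h^d\sum_Dx_D^{-1}\int\chi^2\ \longrightarrow\ \int x^{-1}d\nu_\iota\int\chi^2 .$$

By (A.6), the parameter concentrates at two points whose distance is of order $\tau\asymp n^{-2s(1+\eta)/d}$. Choosing $\eta$ small proves (i).

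*Part (ii).* Take $\pi\equiv1$ and $t=\sum_D\sigma_D\chi_D$, with independent fair signs $\sigma_D$. Hypothesis 1 uses the direction $u_h$, so its parameter is given by (A.6). Hypothesis 0 uses the direction $0$ if $\alpha=\beta$, and $h^\alpha u_1$ if $\alpha<\beta$. Its parameters are exactly $(\theta_0,a_0)$, and its laws also belong to $\mathcal P$.

Expand the products that define $f_\iota$. Terms of degree one in the perturbation have mean zero, so $f_0=f_1$ for $l=1$. Every term of $f_1-f_0$ has degree at least two and contains a factor $h^\beta$. Thus $|f_1-f_0|\le C^lh^{\alpha+\beta}$, and Section A.5 completes the proof. ∎

### A.7. Proof of Theorem 5.3

*Part (i).* Both pairs of scores come from concave criteria, and A1 follows from compactness of $\mathcal J$. In each case there is a smooth function $I$, positive on $\mathcal J$, such that

$$G=\frac{eI(\theta_0+g_0)}{eI(\theta_0+g_0)+(1-e)I(g_0)}.$$

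For the first pair $I=F'$, and for the likelihood scores $I=F'^2/\{F(1-F)\}$. Hence $G$ has smoothness $\alpha\wedge\beta$, and (2.2) gives $s=\min\{(\alpha+\beta)/2,\beta\}$. A link with $0<F<1$ on $\mathbb R$ is not collapsible, so this settles the likelihood case.

Now let $F''/F'\equiv c_3$. For the first pair of scores,

$$G=\frac{E(Xe^{c_3\theta_0X}\mid Z)}{E(e^{c_3\theta_0X}\mid Z)}$$

has smoothness $\alpha$. Moreover,

$$F(\theta_0X+g_0)-F(\theta_0X+a)=e^{c_3\theta_0X}\{F(g_0)-F(a)\}.$$

So A3 holds, and $s=(\alpha+\beta)/2$.

*Part (ii).* Since $\theta$ must not vary with $z$, we need a smooth random field whose one-point law is the same at every $z$. Let $\chi$ be smooth, equal to one on $[-1/2,1/2]^d$ and supported in $(-1,1)^d$. With independent uniform variables $V_j$ on $[0,1]$, put

$$\zeta(z)=\cos\Bigl(2\pi\sum_{j\in\mathbb Z^d}V_j\,\chi(z/h-j)\Bigr).$$

At every $z$, some factor $\chi(z/h-j)$ equals one, so the sum is uniform modulo one. Thus the law of $\zeta(z)$ does not depend on $z$, with $E\zeta=0$ and $E\zeta^2=1/2$. The field has dependence range $2h$, and its derivatives of order $j$ are $O(h^{-j})$.

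Let $\varepsilon=c'h^\alpha$ and $\delta=c'h^\beta$, with $c'$ small enough that the Hölder constraints hold. Take $Z$ uniform. Choose interior points $t_x^0=\theta^0x+a^0$ of $\mathcal J$ for $x=0,1$.

*First construction: $s=(\alpha+\beta)/2$, any link.* Let $\zeta'$ be an independent copy of $\zeta$. The two hypotheses are

$$(\theta,g,e)=(\theta^0,\ a^0+\delta\zeta,\ \tfrac12+\varepsilon\zeta')\qquad\text{and}\qquad(\theta,g,e)=(\theta^1,\ a^1+\delta\zeta,\ \tfrac12+\varepsilon\zeta).$$

With $t_x=\theta^1x+a^1$, single observations have the same law if, for $x=0,1$,

$$E[\{1+2(2x-1)\varepsilon\zeta\}F(t_x+\delta\zeta)]=EF(t_x^0+\delta\zeta).$$

The left side equals $EF(t_x+\delta\zeta)+(2x-1)\varepsilon\delta\{F'(t_x)+O(\delta)\}$. Since $F'>0$, there are solutions

$$t_x=t_x^0-(2x-1)\varepsilon\delta\{1+o(1)\}.$$

Hence $\theta^1-\theta^0=-2\varepsilon\delta\{1+o(1)\}$.

Replacing $t_x$ by $t_x^0$ changes $f_1$ by at most $C^l\varepsilon\delta$. After this replacement, $f_1-f_0$ is the covariance of the product of the treatment probabilities and the product of the response probabilities. These products oscillate by at most $C^l\varepsilon$ and $C^l\delta$, respectively. So $|f_1-f_0|\le C^l\varepsilon\delta$ for a larger $C$, and Section A.5 applies.

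*Second construction: $s=\beta$, $F$ not collapsible.* Choose the points so that $F''/F'$ takes different values at $t_0^0$ and $t_1^0$. Take $e\equiv1/2$. The two hypotheses are

$$(\theta,g)=(\theta^0,a^0)\qquad\text{and}\qquad(\theta,g)=(\theta^1,a^1+\delta\zeta).$$

Single observations have the same law if $EF(t_x+\delta\zeta)=F(t_x^0)$. This gives

$$t_x=t_x^0-\frac{\delta^2}4\,\frac{F''}{F'}(t_x^0)+O(\delta^3),$$

and hence $|\theta^1-\theta^0|\asymp\delta^2$. The first-order term of $f_1$ in $\delta\zeta$ has mean zero, so $|f_1-f_0|\le C^l\delta^2$. Section A.5 applies again.

*Part (iii).* We use close pairs, as in [21], with a statistic of Mantel–Haenszel type. Let $J_{ij}$ indicate that $Z_i$ and $Z_j$ lie in the same cube of side $h$. Let $A_1$ and $A_2$ be the averages over $i\ne j$ of

$$h^{-d}J_{ij}X_iY_i(1-X_j)(1-Y_j)\qquad\text{and}\qquad h^{-d}J_{ij}X_i(1-Y_i)(1-X_j)Y_j .$$

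Both have means bounded above and below. By the Hoeffding decomposition, both have variance $O(n^{-1}+n^{-2}h^{-d})$.

Put $u_i=P(X=1,Y=0\mid Z_i)$, $v_i=P(X=0,Y=0\mid Z_i)$ and $o_i=e^{g_0(Z_i)}$. The logistic form and symmetrization give

$$E(A_1-e^{\theta_0}A_2)=\tfrac12e^{\theta_0}h^{-d}E\{J_{12}(u_1v_2-u_2v_1)(o_1-o_2)\}=O(h^{\alpha\wedge\beta+\beta})=O(h^{2s}).$$

With $h\asymp n^{-2/(4s+d)}$, we obtain

$$\log(A_1/A_2)-\theta_0=O_P\bigl(n^{-1/2}+n^{-4s/(4s+d)}\bigr).$$

If $d\le2$, then $s\le d/4$ forces $\beta<1$. The remaining case $s>d/4$ follows from part (i) and the parametric lower bound. ∎

## References

[1] Bickel, P. J. and Ritov, Y. (1988). Estimating integrated squared density derivatives: Sharp best order of convergence estimates. *Sankhyā A* **50** 381–393.

[2] Birgé, L. and Massart, P. (1995). Estimation of integral functionals of a density. *Ann. Statist.* **23** 11–29.

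[3] Bonhomme, S., Jochmans, K. and Weidner, M. (2024). A Neyman-orthogonalization approach to the incidental parameter problem. Preprint.

[4] Boucheron, S., Lugosi, G. and Massart, P. (2013). *Concentration Inequalities.* Oxford Univ. Press.

[5] Cattaneo, M. D., Crump, R. K. and Jansson, M. (2013). Generalized jackknife estimators of weighted average derivatives. *J. Amer. Statist. Assoc.* **108** 1243–1256.

[6] Cattaneo, M. D., Jansson, M. and Ma, X. (2019). Two-step estimation and inference with possibly many included covariates. *Rev. Econ. Stud.* **86** 1095–1122.

[7] Cheng, G. and Shang, Z. (2015). Joint asymptotics for semi-nonparametric regression models with partially linear structure. *Ann. Statist.* **43** 1351–1390.

[8] Chernozhukov, V., Chetverikov, D., Demirer, M., Duflo, E., Hansen, C., Newey, W. and Robins, J. (2018). Double/debiased machine learning for treatment and structural parameters. *Econom. J.* **21** C1–C68.

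[9] Dhaene, G. and Jochmans, K. (2015). Split-panel jackknife estimation of fixed-effect models. *Rev. Econ. Stud.* **82** 991–1030.

[10] Donald, S. G. and Newey, W. K. (1994). Series estimation of semilinear models. *J. Multivariate Anal.* **50** 30–40.

[11] Gail, M. H., Wieand, S. and Piantadosi, S. (1984). Biased estimates of treatment effect in randomized experiments with nonlinear regressions and omitted covariates. *Biometrika* **71** 431–444.

[12] Jin, J. and Syrgkanis, V. (2025). Sharp structure-agnostic lower bounds for general functional estimation. Preprint.

[13] Kerkyacharian, G. and Picard, D. (1996). Estimating nonquadratic functionals of a density using Haar wavelets. *Ann. Statist.* **24** 485–507.

[14] Koltchinskii, V. (2022). Estimation of smooth functionals of covariance operators: Jackknife bias reduction and bounds in terms of effective rank. Preprint.

[15] Lepski, O., Nemirovski, A. and Spokoiny, V. (1999). On estimation of the $L_r$ norm of a regression function. *Probab. Theory Related Fields* **113** 221–253.

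[16] Liu, L., Mukherjee, R., Newey, W. K. and Robins, J. M. (2017). Semiparametric efficient empirical higher order influence function estimators. arXiv:1705.07577.

[17] Mammen, E. and van de Geer, S. (1997). Penalized quasi-likelihood estimation in partial linear models. *Ann. Statist.* **25** 1014–1035.

[18] Murphy, S. A. and van der Vaart, A. W. (2000). On profile likelihood. *J. Amer. Statist. Assoc.* **95** 449–465.

[19] Newey, W. K. (1994). The asymptotic variance of semiparametric estimators. *Econometrica* **62** 1349–1382.

[20] Newey, W. K. and Robins, J. M. (2018). Cross-fitting and fast remainder rates for semiparametric estimation. arXiv:1801.09138.

[21] Robins, J., Li, L., Tchetgen, E. and van der Vaart, A. (2008). Higher order influence functions and minimax estimation of nonlinear functionals. *IMS Collections* **2** 335–421.

[22] Robins, J., Tchetgen Tchetgen, E., Li, L. and van der Vaart, A. (2009). Semiparametric minimax rates. *Electron. J. Stat.* **3** 1305–1321.

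[23] Rotnitzky, A., Smucler, E. and Robins, J. M. (2021). Characterization of parameters with a mixed bias property. *Biometrika* **108** 231–238.

[24] Schucany, W. R., Gray, H. L. and Owen, D. B. (1971). On bias reduction in estimation. *J. Amer. Statist. Assoc.* **66** 524–533.

[25] Shen, Y., Gao, C., Witten, D. and Han, F. (2020). Optimal estimation of variance in nonparametric regression with random design. *Ann. Statist.* **48** 3589–3618.

[26] Tan, Z. (2019). On doubly robust estimation for logistic partially linear models. *Statist. Probab. Lett.* **155** 108577.

[27] Zeng, Z., Balakrishnan, S., Han, Y. and Kennedy, E. H. (2024). Causal inference with high-dimensional discrete covariates. Preprint.
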